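\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\begin{document}

\begin{center}
\large\bf Mori fibre structures on divisors\\ and non-rationality of singular Fano varieties
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.5cm}

\begin{quote}\small
We prove that all structures of a Mori fibre space on a divisor $V\subset Y$ extend to the ambient variety, provided that $|2K_Y+3V|$ has a member not containing $V$ and a Lefschetz condition holds. Such a divisor is never rational. In particular, ${\mathbb Q}$-factorial Fano hypersurfaces and double spaces with elementary singularities are not ruled when their degree is at least twice their index. No general position is assumed.
\end{quote}\vspace{0.5cm}

\section*{Introduction}

{\bf 0.1. Non-rationality of Fano varieties.} We work over ${\mathbb C}$. A {\it Mori fibre space} is a surjective morphism $f\colon V^\sharp\to S$ of normal projective varieties, with connected fibres of positive dimension and relative Picard number one, such that $V^\sharp$ is ${\mathbb Q}$-factorial and terminal and $-K_{V^\sharp}$ is $f$-ample. A variety is {\it ruled} if it is birational to a product $S\times{\mathbb P}^1$. The basic question about a Fano variety is which Mori fibre spaces are birational to it. The rationality problem is its first instance.

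Consider a hypersurface $V\subset{\mathbb P}^{M+1}$ of degree $d$ and index $r=M+2-d\geq1$. For $r=1$ the method of maximal singularities answers the question for all smooth $V$ of dimension at least three [2,3,4]. In [1] Pukhlikov showed that the stronger property of divisorial canonicity survives when a hypersurface or a double space of index one acquires non-degenerate double points, under conditions of general position. Under similar conditions the method reaches index two [5,6].

For higher index, Koll\'ar [7] proved that a {\it very general} hypersurface is not ruled if $d\geq2\lceil(M+3)/3\rceil$, and is not birational to a conic bundle if $d\geq3\lceil(M+3)/4\rceil$. For non-rationality the bound was lowered by Schreieder [8] and recently to $d\geq5$ by Hotchkiss [9]. These arguments use degeneration and do not apply to an arbitrary member of the family. The theory of atoms [10] does give results about every member, by computing quantum cohomology of smooth models. See [11] for weighted complete intersection fourfolds and [12] for three-dimensional conic bundles.

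In this paper we give a criterion which works in every dimension and in an arbitrary ambient variety, allows singularities, and is checked by exhibiting one effective divisor.\vspace{0.3cm}

{\bf 0.2. Formulation of the main result.} Let $Y$ be a smooth projective variety, $V\subset Y$ a smooth prime divisor of dimension $M\geq2$, and $q\geq1$ an integer. We write $N^1$ for the space of ${\mathbb R}$-divisors modulo numerical equivalence.

{\bf Definition 0.1.} The pair $(Y,V)$ satisfies {\it the condition} $(A_q)$ if there is an effective divisor
$$
D\sim qK_Y+(q+1)V,
$$
not containing $V$, such that $N^1(V)$ is spanned by the restrictions of divisors on $Y$ together with the irreducible components of $D\cap V$. The pair is {\it trivial} if some birational map $Y\dashrightarrow V\times{\mathbb P}^1$ takes $V$ birationally onto $V\times\{0\}$.

{\bf Theorem 1.} {\it Assume that $(Y,V)$ satisfies $(A_q)$. If $q=1$, assume also that the pair is not trivial. Let $f\colon V^\sharp\to S$ be a Mori fibre space and $\chi\colon V\dashrightarrow V^\sharp$ a birational map. Then there exist a normal projective variety $Y^\sharp$ containing $V^\sharp$ as a prime ${\mathbb Q}$-Cartier divisor, a birational map $Y\dashrightarrow Y^\sharp$ extending $\chi$, and a morphism $g\colon Y^\sharp\to S$ with connected fibres extending $f$, such that the pair $(Y^\sharp,V^\sharp)$ is canonical, the divisor $V^\sharp$ is $g$-ample, and}
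$$
qK_{Y^\sharp}+(q+1)V^\sharp\sim0.
$$

Few Mori fibre spaces admit such an embedding. This gives

{\bf Theorem 2.} {\it Assume that $(Y,V)$ satisfies $(A_q)$ with $q\geq2$.

{\rm (i)} The variety $V$ is not rational. If it is rationally connected, then it is not ruled.

{\rm (ii)} Let $F$ be a general fibre of a Mori fibre space birational to $V$. Then the graded ring $\bigoplus_{j\geq0}H^0(F,-jK_F)$ has no presentation in which all relations have degree less than $q$. In particular, $V$ is not birational to a conic bundle if $q\geq3$, nor to a fibration into del Pezzo surfaces if $q\geq7$.

{\rm (iii)} For every $m$ there is a number $q(m)$, depending on $m$ only, such that $q>q(m)$ implies $\dim F>m$.}\vspace{0.3cm}

{\bf 0.3. Applications.} For ample divisors the criterion takes a very short form.

{\bf Theorem 3.} {\it Let $V$ be a smooth ample divisor on a smooth projective variety $Y$ of dimension at least four. If $|2K_Y+3V|\neq\emptyset$, then $V$ is not rational.}

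Now let $V$ be a Fano variety of dimension $M\geq3$ of one of the two types studied in [1], but of arbitrary index $r\geq1$:
\begin{itemize}
\item a hypersurface of degree $d$ in ${\mathbb P}^{M+1}$, so that $r=M+2-d$;
\item a double cover of ${\mathbb P}^M$ branched over a hypersurface of even degree $d$, so that $r=M+1-d/2$.
\end{itemize}
A hypersurface singularity is {\it ordinary} if its projectivized tangent cone is smooth. It is {\it quadratic of rank $k$} if its equation starts with a quadratic form of rank $k$. Quadratic singularities need not be isolated.

{\bf Theorem 4.} {\it Let $q\geq2$ be an integer with $d\geq qr$. Assume that the class group of $V$ has rank one, and that every singular point of $V$ is either ordinary of multiplicity at most $qM/(q+1)$ or quadratic of rank at least $4$. Then $V$ is not ruled, and the claims {\rm (ii)} and {\rm (iii)} of Theorem 2 hold for $V$.}

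By Grothendieck's theorems, the assumption on the class group amounts to ${\mathbb Q}$-factoriality and is automatic if $\mathop{\rm codim}\mathop{\rm Sing}V\geq4$. For example, let $M\geq4$ and let $V\subset{\mathbb P}^{M+1}$ be a Fano hypersurface with any number of nodes, in any position. Then $V$ is not ruled if $d\geq\frac23(M+2)$, and is not birational to a conic bundle if $d\geq\frac34(M+2)$.

{\bf Theorem 5.} {\it Let $V\to S$ be a flat conic bundle of relative Picard number one with discriminant $\Delta$, where $V$ and $S$ are smooth and projective and $\dim S\geq2$. If $|2K_S+\Delta|\neq\emptyset$, then $V$ is not rational.}

For a rational surface $S$ this is Shokurov's conjecture, recently proved in [12] by quantum cohomology. Non-rationality of ${\mathbb Q}$-factorial nodal quartic double solids, a case of Theorem 4, is also proved there.

Theorem 2 fails for $q=1$, since rational smooth cubic fourfolds exist. In that case we have

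{\bf Theorem 6.} {\it If $(Y,V)$ satisfies $(A_1)$ and $V$ is ruled, then the pair is trivial. In particular, every rational smooth cubic fourfold is taken to a hyperplane by a Cremona transformation of ${\mathbb P}^5$.}\vspace{0.3cm}

{\bf 0.4. The structure of the paper and the scheme of the proof.} We do not study the maximal singularities of $\chi$. Instead we resolve $\chi$ by blow ups of $Y$, and continue to blow up until the strict transform $W$ of $V$ has normal bundle exactly $-qK_W$. In \S1 we run the minimal model program for $K_Y+W+A$, with $A$ ample, and follow its effect on $W$. This produces an ambient fibre space as in Theorem 1.

To obtain the {\it prescribed} Mori fibre space we must be able to prescribe the class $A|_W$. In general an ample class on a divisor need not come from an ample class on the ambient variety. The main step, made in \S2, is that for our pair it always does, after blowing up away from $W$. The reason is that the classes which extend can be moved in the direction of the normal bundle and, by the minimal model program, in the direction of $K_W$. We have made these two directions opposite. Going forth and back returns a limit of extendable classes to its place and shows that it extends too.

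In \S3 we prove Theorems 1, 2 and 6, and in \S4 Theorems 3, 4 and 5.\vspace{0.3cm}

{\bf 0.5. Remark.} The problem of extending a {\it morphism} from an ample divisor goes back to Sommese [13]; for Mori contractions see [14]. Theorem 1 is a birational statement of that kind. The control of a divisor along the ambient program in Lemma 1.1 is modelled on an argument of de Fernex and Hacon [15, Theorem 4.1] for a fibre of a family. Cremona equivalence of divisors is studied in [16], and fibrations of ${\mathbb P}^5$ having a cubic as a rational section are used in [17] to construct rational cubics. Theorem 6 shows that every rational smooth cubic fourfold has such a fibration.

We do not obtain a complete list of Mori fibre structures in higher index. Nor does our criterion prove non-rationality for $r<d<2r$, for instance for the cubic threefold. The assumption on the class group cannot be dropped, as the rational Burkhardt quartic shows.

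\section{The minimal model program on the ambient variety}

{\bf 1.1. Tight pairs.} In \S\S1--2 the integer $q\geq1$ is fixed.

{\bf Definition 1.1.} A pair $(Y,W)$ is {\it tight} if it satisfies $(A_q)$ with a divisor $D$ disjoint from $W$ and, in the case $q=1$, is not trivial.

For a tight pair the restriction map $\rho\colon N^1(Y)\to N^1(W)$ is surjective, and
\begin{equation}\label{a1}
W-D\sim-q(K_Y+W),\qquad W|_W\sim-qK_W.
\end{equation}
A birational morphism $\pi\colon Y'\to Y$ of smooth projective varieties is a {\it modification away from $W$} if it is an isomorphism over a neighbourhood of $W$. The pair $(Y',W)$ is then tight as well, with the divisor $\pi^*D+qK_{Y'/Y}$.

{\bf Proposition 1.1.} {\it Under the assumptions of Theorem 1 there is a sequence of blow ups $Y^+\to Y$ such that the pair $(Y^+,W)$ is tight, where $W$ is the strict transform of $V$, and the induced map $W\to V^\sharp$ is a morphism.}

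{\bf Proof.} Let $\pi\colon Y'\to Y$ be the blow up of a smooth irreducible subvariety $B\subset V$ of codimension $c$ in $V$, with exceptional divisor $E$. The strict transform $V'$ is the blow up of $V$ along $B$, and
$$
qK_{Y'}+(q+1)V'\sim D'=\pi^*D+(qc-q-1)E.
$$
If $c\geq2$, then $D'$ is effective. The space $N^1(V')$ is spanned by $E|_{V'}$ and the pull back of $N^1(V)$, and the strict transforms of the components of $D\cap V$ lie in $D'$. So $(A_q)$ is preserved. By Hironaka's theorem, after several such blow ups we may assume that $\chi$ is a morphism and that all components of $D\cap V$ are smooth.

Now let $B$ be one of these components, so that $c=1$. Then $V'\cong V$, the divisor $D'=\pi^*D-E$ is effective, and $D'|_{V'}=D|_V-B$. Since $B=E|_{V'}$ has become the restriction of an ambient divisor, $(A_q)$ is again preserved. After finitely many steps we get $D|_V=0$. Triviality of the pair is not affected by any of these blow ups. Q.E.D.\vspace{0.3cm}

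{\bf 1.2. The steps of the program.} Let $(Y,W)$ be a tight pair. Let $A$ be an ample ${\mathbb Q}$-divisor on $Y$ such that $K_W+A_W$ is pseudo-effective, where $A_W=A|_W$.

For rational $t>0$ we have $W+tA=(1-\delta)W+(tA+\delta W)$, and the last summand is ample for small $\delta$. Hence $W+tA$ is ${\mathbb Q}$-linearly equivalent to a big klt boundary. By [18, Corollary 1.4.2], the $(K_Y+W+A)$-program with scaling of a multiple of $A$ terminates. Let
$$
Y=Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_k
$$
be its divisorial contractions and flips. All the $Y_i$ are ${\mathbb Q}$-factorial. Denote by $W_i,A_i,D_i$ the direct images of $W,A,D$, and set
$$
L_i(t)=K_{Y_i}+W_i+tA_i.
$$
The $i$-th step is given by an extremal ray $R_i$ and a number $t_i>1$, where $t_0\geq t_1\geq\dots$, the divisor $L_i(t_i)$ is nef, $L_i(t_i)\cdot R_i=0$ and $L_i(1)\cdot R_i<0$. Thus $A_i\cdot R_i>0$ and
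\begin{equation}\label{a2}
L_i(t)\cdot R_i<0\quad\mbox{for all } t<t_i.
\end{equation}
In particular, $R_i$ is $(K_{Y_i}+W_i)$-negative. At the end, either $L_k(1)$ is nef or there is a ray $R_k$ of fibre type with the same properties.

Let $\varphi_i$ be the contraction of $R_i$. For $i<k$ let $Z_{i+1}\subset Y_{i+1}$ be the flipped locus or the image of the contracted divisor.

{\bf Lemma 1.1.} {\it For every $i\leq k$ the following claims hold.

{\rm (a)} The divisor $W$ is not contracted on $Y_i$, the pair $(Y_i,W_i)$ is canonical, $Y_i$ is terminal and $W_i$ is normal.

{\rm (b)} If $i\geq1$, then $Z_i$ contains no prime divisor of $W_i$. Consequently, the map $Y_i\dashrightarrow Y$ is an open embedding on an open set $U_i$ such that $W_i\setminus U_i$ has codimension at least two in $W_i$.

{\rm (c)} $D_i\cap W_i=\emptyset$.

\noindent Moreover, the divisor $L_k(1)$ is nef.}

{\bf Proof.} For $i=0$ the claims are clear. Suppose that (a) and (b) hold for some $i$. The effective divisor $D_i$ is ${\mathbb Q}$-Cartier, so $D_i\cap W_i$ is either empty or of pure codimension one in $W_i$. It does not meet $U_i$, which proves (c).

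Suppose that there is a ray $R_i$, and take a rational $t\in(1,t_i)$. The divisor $K_W+tA_W$ is big. By (b) and the normality of $W_i$, some multiple of $L_i(t)|_{W_i}$ has a non-zero section. By (\ref{a2}), the curves in $W_i$ contracted by $\varphi_i$ do not cover $W_i$. So $\varphi_i$ is generically finite on $W_i$.

If $\varphi_i$ is of fibre type, its general fibre is therefore a smooth rational curve $C$ with $K_{Y_i}\cdot C=-2$ and $W_i\cdot C\geq1$. Since $(K_{Y_i}+W_i)\cdot C<0$, we get $W_i\cdot C=1$, and then
$$
0\leq D_i\cdot C=1-q.
$$
So $q=1$ and $W_i$ is a rational section of a fibration into rational curves. This means that the pair is trivial, which was excluded. Hence $\varphi_i$ is birational, and it does not contract $W_i$.

Let $E\neq W$ be a prime divisor on or over $Y$. By [19, Lemma 3.38], the discrepancies satisfy
\begin{equation}\label{a3}
a(E,Y_{i+1},W_{i+1})\geq a(E,Y_i,W_i)\geq0,
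\end{equation}
and the first inequality is strict if the centre of $E$ lies in $Z_{i+1}$. Therefore $(Y_{i+1},W_{i+1})$ is canonical and $Y_{i+1}$ is terminal. The pair is plt, so $W_{i+1}$ is normal [19, Proposition 5.51].

Finally, let $\Gamma$ be a prime divisor of $W_{i+1}$. A terminal variety is smooth in codimension two, so the blow up of $\Gamma$ gives a divisor of discrepancy $1-\mathop{\rm mult}_\Gamma W_{i+1}\leq0$. By the strict form of (\ref{a3}), $\Gamma\not\subset Z_{i+1}$. This completes the induction. We have also seen that no ray of fibre type occurs, so $L_k(1)$ is nef. Q.E.D. for the lemma.

Fix a rational number $t_*>1$, with $t_*<t_{k-1}$ if $k\geq1$. For rational $t\in[1,t_*]$ the divisor $L_k(t)$ is nef, and by (\ref{a2}) the variety $Y_k$ is a minimal model of $K_Y+W+tA$. Hence $L_k(t)$ is semiample [18, Corollary 3.9.2].\vspace{0.3cm}

{\bf 1.3. The ample case.}

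{\bf Proposition 1.2.} {\it If $K_W+A_W$ is ample, then the stable base locus of $K_Y+W+A$ does not meet $W$.}

{\bf Proof.} Sufficiently divisible multiples of $K_Y+W+A$ and of the semiample divisor $L_k(1)$ have the same sections. So it is enough to show that every step is an isomorphism near $W$. Suppose that this is true up to $Y_i$. Then $W_i\cong W$ is smooth and $L_i(1)|_{W_i}$ is ample, so $\varphi_i$ is finite on $W_i$. In particular, $W_i\cdot R_i\geq0$. If $W_i\cdot R_i=0$, then no contracted curve meets $W_i$, as required. Assume that $W_i\cdot R_i>0$.

If $\varphi_i$ is divisorial, its exceptional divisor cuts out a non-zero divisor on $W_i$. Since $\varphi_i$ is finite on $W_i$, the image is a divisor of $W_{i+1}$ lying in $Z_{i+1}$. This contradicts Lemma 1.1(b).

If the step is a flip, then $W_{i+1}$ is negative on the flipped curves and so contains them. The finite birational morphism $W_i\to\varphi_i(W_i)$ is the normalization. Hence $W_{i+1}\to\varphi_i(W_i)$ lifts to a birational morphism $W_{i+1}\to W_i$. It contracts the flipped curves and is an open embedding outside $Z_{i+1}$. As $W_i$ is smooth, the exceptional set of this morphism contains a divisor. This again contradicts Lemma 1.1(b). Q.E.D.\vspace{0.3cm}

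{\bf 1.4. The boundary case.} For rational $t\geq1$ let $W(t)$ be the Proj of the section ring of $K_W+tA_W$. It comes with a natural rational map $W\dashrightarrow W(t)$. Recall that a {\it birational contraction} is a birational map whose inverse contracts no divisor.

{\bf Proposition 1.3.} {\it Assume that $K_W+A_W$ is pseudo-effective but not big. Then there are a birational contraction $Y\dashrightarrow Y^\sharp$ onto a normal projective variety and a surjective morphism $g\colon Y^\sharp\to T$ with connected fibres, with the following properties.

{\rm (i)} All components of $D$ are contracted, and $W$ is not. Its image $W^\sharp$ is ${\mathbb Q}$-Cartier and $g$-ample.

{\rm (ii)} The pair $(Y^\sharp,W^\sharp)$ is canonical, and $qK_{Y^\sharp}+(q+1)W^\sharp\sim0$.

{\rm (iii)} The maps $W\dashrightarrow T$ and $W\dashrightarrow W^\sharp$ are the natural maps onto $W(1)$ and $W(t)$ respectively, for any rational $t>1$ close to $1$.}

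{\bf Proof.} Let $Y_k\to T$ be the morphism with connected fibres onto a normal variety defined by $L_k(1)$. The divisor $A_k$ is big, and it is nef over $T$ because $L_k(t_*)$ is nef. By (\ref{a1}),
\begin{equation}\label{a4}
W_k\equiv_T qA_k+D_k.
\end{equation}
So $W_k$ is big over $T$. It is also nef over $T$. Indeed, it is non-negative on curves not contained in it, and on curves contained in it we use (\ref{a4}) and Lemma 1.1(c). Therefore $W_k-K_{Y_k}\equiv_T2W_k+A_k$ is nef and big over $T$.

By the relative base point free theorem [19, Theorem 3.24], $W_k$ is semiample over $T$. We get a factorization
$$
Y_k\stackrel{h}{\longrightarrow}Y^\sharp\stackrel{g}{\longrightarrow}T,
$$
where $h$ is birational, $W^\sharp=h_*W_k$ is ${\mathbb Q}$-Cartier and $g$-ample, and $W_k=h^*W^\sharp$. In particular, $W_k$ is not contracted.

Let us compare the section rings on $W$ and $W_k$. Take a common resolution $\alpha\colon\widehat Y\to Y$, $\beta\colon\widehat Y\to Y_k$, which is an isomorphism over $U_k$ and on which the strict transform $\widehat W$ is smooth. For rational $t\in[1,t_*]$ we have
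$$
\alpha^*(K_Y+W+tA)=\beta^*L_k(t)+E_t,
$$
where $E_t\geq0$ is supported over $Y_k\setminus U_k$. By Lemma 1.1(b), the effective divisor $E_t|_{\widehat W}$ is exceptional over $W_k$. So $K_W+tA_W$ and $L_k(t)|_{W_k}$ have the same sections in sufficiently divisible degrees. Thus $L_k(t)|_{W_k}$ defines a morphism with connected fibres $W_k\to W(t)$.

Since $\dim W(1)<M$, through a general point of $W^\sharp$ there is a curve $C\subset W^\sharp$ contracted by $g$. We claim that $g(W^\sharp)=T$. Otherwise take an effective Cartier divisor on $T$ containing $g(W^\sharp)$. Its pull back is $aW^\sharp+R$, where $a>0$ and $R\geq0$ does not contain $W^\sharp$. This gives the contradiction $0=aW^\sharp\cdot C+R\cdot C>0$. So $g(W^\sharp)=T$ and $\dim T<M$.

The set $h(D_k)$ does not meet the $g$-ample divisor $W^\sharp$, because $D_k$ does not meet $W_k=h^{-1}(W^\sharp)$. Hence $h(D_k)$ is finite over $T$ and has dimension less than $M$. This proves (i). Pushing $D_k$ forward, we get $qK_{Y^\sharp}+(q+1)W^\sharp\sim0$, and so
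$$
K_{Y_k}+W_k=h^*(K_{Y^\sharp}+W^\sharp)+\frac1qD_k.
$$
Since $(Y_k,W_k)$ is canonical, (ii) follows. In particular, $W^\sharp$ is normal.

A general fibre of $g$ is a normal variety of dimension at least two, so the ample divisor cut out on it by $W^\sharp$ is connected. Therefore $W_k\to T$ has connected fibres, and $T=W(1)$.

Finally, let $1<t<t_*$. Then $L_k(t)$ is a positive combination of the nef divisors $L_k(1)$ and $L_k(t_*)$. So it vanishes on a curve $C\subset W_k$ if and only if $L_k(1)\cdot C=A_k\cdot C=0$. By (\ref{a4}), this happens if and only if $h$ contracts $C$. The morphisms $W_k\to W(t)$ and $W_k\to W^\sharp$ have connected fibres and normal targets, and contract the same curves. Hence they coincide. Q.E.D. for the proposition.

\section{Extension of ample classes}

{\bf 2.1. Classes that are positive along the divisor.} In this section $(Y,W)$ is a tight pair. Our aim is the following fact.

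{\bf Proposition 2.1.} {\it Assume that $K_W$ is not pseudo-effective. Then for every ample ${\mathbb Q}$-divisor $P$ on $W$ there are a modification $Y'\to Y$ away from $W$ and an ample ${\mathbb Q}$-divisor $A$ on $Y'$ such that $A|_W\equiv P$.}

We use the augmented base locus ${\bf B}_+(B)$ of a class $B\in N^1(Y)$, see [20]. A point $x$ lies outside ${\bf B}_+(B)$ if and only if $B\equiv A+E$, where $A$ is an ample ${\mathbb R}$-divisor and $E$ is an effective ${\mathbb R}$-divisor not passing through $x$. Set
$$
{\cal C}=\{B\in N^1(Y)\mid{\bf B}_+(B)\cap W=\emptyset\}.
$$
This is an open convex cone. It contains the ample cone, and it is preserved by adding effective divisors disjoint from $W$, such as $D$.

For a ${\mathbb Q}$-divisor $B$ with class in ${\cal C}$ there is a modification $\pi\colon Y'\to Y$ away from $W$ such that
\begin{equation}\label{b1}
\pi^*B\sim_{\mathbb Q}A+E,\qquad A\mbox{ ample},\quad E\geq0,\quad E\cap W=\emptyset.
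\end{equation}
Indeed, for a small ample ${\mathbb Q}$-divisor $H$ the stable base locus of $B-H$ misses $W$. Resolve the base ideal of a suitable multiple of $B-H$ by blow ups over its base locus. Then make $\pi^*H$ ample by subtracting a small effective exceptional divisor.

We also need the {\it moving Seshadri constant} $\epsilon(\|B\|;x)$, see [21, Definition 6.1]. It is zero if $x\in{\bf B}_+(B)$. Otherwise it is the supremum of the usual Seshadri constants $\epsilon(A;x)$ over all decompositions $\pi^*B\equiv A+E$. Here $\pi$ is a birational morphism from a smooth projective variety which is an isomorphism near $x$, the ${\mathbb Q}$-divisor $A$ is ample, and $E\geq0$ does not pass through $x$. By [21, Theorem 6.2], {\it for a fixed point $x$ the function $B\mapsto\epsilon(\|B\|;x)$ is continuous on $N^1(Y)$.}\vspace{0.3cm}

{\bf 2.2. Two opposite directions.}

{\bf Lemma 2.1.} {\it Let $B$ lie in the closure $\overline{\cal C}$, and let $\varepsilon>0$ be a rational number such that $\rho(B+\varepsilon W)$ is ample. Then $B+\varepsilon W\in{\cal C}$.}

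{\bf Proof.} Fix $x\in W$ and choose rational classes $B_j\in{\cal C}$ converging to $B$. Write $\pi_j^*B_j\sim_{\mathbb Q}A_j+E_j$ as in (\ref{b1}). The restrictions $(A_j+\varepsilon W)|_W\equiv\rho(B_j+\varepsilon W)$ converge to an ample class. So for large $j$ they are ample, and there is $c>0$, independent of $j$, such that
$$
(A_j+\varepsilon W)\cdot C\geq c\mathop{\rm mult}\nolimits_xC\quad\mbox{for all curves } C\subset W.
$$
For a curve $C\not\subset W$ we have
$$
(A_j+\varepsilon W)\cdot C\geq\varepsilon W\cdot C\geq\varepsilon\mathop{\rm mult}\nolimits_xC.
$$
The same two cases show that $(1-\delta)A_j+\varepsilon W$ is nef for small $\delta>0$, so $A_j+\varepsilon W$ is ample. The decomposition $\pi_j^*(B_j+\varepsilon W)\sim_{\mathbb Q}(A_j+\varepsilon W)+E_j$ now shows that $x\notin{\bf B}_+(B_j+\varepsilon W)$ and
$$
\epsilon(\|B_j+\varepsilon W\|;x)\geq\min(c,\varepsilon).
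$$
By continuity $\epsilon(\|B+\varepsilon W\|;x)>0$, that is, $x\notin{\bf B}_+(B+\varepsilon W)$. Q.E.D.

{\bf Lemma 2.2.} {\it Let $B\in{\cal C}$, and let $\varepsilon>0$ be a rational number such that $\rho(B)+\varepsilon K_W$ is ample. Then $B+\varepsilon(K_Y+W)\in{\cal C}$.}

{\bf Proof.} Both assumptions are open. So we can write $B=B'+H$, where $H$ is a small ample class and $B'$ is a ${\mathbb Q}$-divisor satisfying the same assumptions. Let $\pi^*B'\sim_{\mathbb Q}A+E$ be as in (\ref{b1}). By Proposition 1.2, applied to $(Y',W)$ and $\varepsilon^{-1}A$, the stable base locus of $A+\varepsilon(K_{Y'}+W)$ misses $W$. Adding $E$ and pushing forward to $Y$, we get the same for $B'+\varepsilon(K_Y+W)$. After adding $H$ we obtain a class in ${\cal C}$. Q.E.D.

{\bf Lemma 2.3.} {\it If $B\in\overline{\cal C}$ and $\rho(B)$ is ample, then $B+D\in{\cal C}$.}

{\bf Proof.} For a small rational $\varepsilon\in(0,1)$, Lemma 2.1 gives $B+\varepsilon W\in{\cal C}$. By (\ref{a1}),
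$$
(B+\varepsilon W)+\varepsilon q(K_Y+W)\equiv B+\varepsilon D.
$$
The restriction of this class to $W$ is the ample class $\rho(B)$. So $B+\varepsilon D\in{\cal C}$ by Lemma 2.2. It remains to add $(1-\varepsilon)D$. Q.E.D.\vspace{0.3cm}

{\bf 2.3. Proof of Proposition 2.1.} Each use of Lemma 2.3 adds a copy of $D$. We first show that these copies do not accumulate.

{\bf Lemma 2.4.} {\it Assume that $K_W$ is not pseudo-effective. For every bounded set $\Omega\subset N^1(Y)$ there is an integer $\lambda_0\geq0$ with the following property: if $B\in\Omega$ and $B+\lambda D\in{\cal C}$ for some $\lambda\geq\lambda_0$, then $B+\lambda_0D\in{\cal C}$.}

{\bf Proof.} The pseudo-effective threshold of $K_W$ with respect to an ample divisor is rational [18, Corollary 1.1.7]. So there is an ample ${\mathbb Q}$-divisor on $Y$ to which Proposition 1.3 applies. We get a birational contraction $Y\dashrightarrow Y^\sharp$ which contracts $D$. Replacing $Y^\sharp$ by a small ${\mathbb Q}$-factorialization [18, Corollary 1.4.3], we may assume that it is ${\mathbb Q}$-factorial.

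Let $\alpha\colon\widehat Y\to Y$ and $\beta\colon\widehat Y\to Y^\sharp$ be a common resolution. For an ${\mathbb R}$-divisor $E$ on $Y$ set
$$
\Theta(E)=\alpha^*E-\beta^*\beta_*\alpha^*E.
$$
This divisor is $\beta$-exceptional and is linear in $E$. By the negativity lemma it depends only on the numerical class of $E$. If $E$ is effective, then $\alpha^*E\geq\Theta(E)$. Since $\alpha^*D$ is $\beta$-exceptional, $\Theta(D)=\alpha^*D$.

Let $\Omega'$ be a bounded open set containing $\Omega$. If $E\equiv B'+\lambda D$ is effective and $B'\in\Omega'$, then $\alpha^*E\geq\Theta(B')+\lambda\alpha^*D$, and the coefficients of $\Theta(B')$ are bounded. Comparing coefficients along the components of $D$, we find $\lambda_0$, depending on $\Omega'$ only, such that
\begin{equation}\label{b2}
E\geq(\lambda-\lambda_0)D.
\end{equation}

Now let $B\in\Omega$, $B+\lambda D\in{\cal C}$ and $x\in W$. Write $B+\lambda D\equiv A+E$, with $A$ ample and $E\geq0$ not passing through $x$. Moving most of $A$ into $E$, we may assume that $B-A\in\Omega'$. By (\ref{b2}),
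$$
B+\lambda_0D\equiv A+\bigl(E-(\lambda-\lambda_0)D\bigr)
$$
is a decomposition of the same kind. Hence $x\notin{\bf B}_+(B+\lambda_0D)$. Q.E.D. for the lemma.

Since $\rho$ is surjective, there is a rational class $B_1\in N^1(Y)$ with $\rho(B_1)\equiv P$. Take an ample class $B_0$ and set $B_s=(1-s)B_0+sB_1$ for $s\in[0,1]$. All the classes $\rho(B_s)$ are ample. Let $\lambda_0$ be given by Lemma 2.4 for this segment, and consider the set
$$
J=\{s\in[0,1]\mid B_s+\lambda_0D\in{\cal C}\}.
$$
It is open in $[0,1]$ and contains $0$. If $s$ lies in its closure, then $B_s+\lambda_0D\in\overline{\cal C}$. By Lemma 2.3 we get $B_s+(\lambda_0+1)D\in{\cal C}$, and then $s\in J$ by Lemma 2.4. So $J$ is also closed, and $1\in J$.

Apply (\ref{b1}) to $B_1+\lambda_0D$. The resulting ample divisor $A$ satisfies $A|_W\equiv P$. Q.E.D. for Proposition 2.1.

\section{Extension of Mori fibre structures}

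{\bf 3.1. Proof of Theorem 1.} By Proposition 1.1 we may replace $(Y,V)$ by a tight pair $(Y,W)$ with a birational morphism $p\colon W\to V^\sharp$. The variety $W$ is uniruled, so $K_W$ is not pseudo-effective.

Since $V^\sharp$ is terminal, $K_W=p^*K_{V^\sharp}+E$, where $E$ contains every $p$-exceptional divisor with a positive coefficient. Choose an ample divisor $L$ on $S$ such that $f^*L-K_{V^\sharp}$ is ample. Since $V^\sharp$ is ${\mathbb Q}$-factorial, there is an effective exceptional ${\mathbb Q}$-divisor $\Xi$ with $-\Xi$ ample over $V^\sharp$ [19, Lemma 2.62]. Taking $\Xi$ small, we may assume that $E\geq2\Xi$ and that
$$
P=p^*(f^*L-K_{V^\sharp})-\Xi
$$
is ample. By Proposition 2.1, after a modification away from $W$ there is an ample ${\mathbb Q}$-divisor $A$ on $Y$ with $A_W\equiv P$.

The sheaves $R^1p_*{\cal O}_W$ and $R^1f_*{\cal O}_{V^\sharp}$ vanish, so $\mathop{\rm Pic}^0S\to\mathop{\rm Pic}^0W$ is surjective. After adding a numerically trivial ${\mathbb Q}$-divisor to $L$, we may therefore assume that $A_W\sim_{\mathbb Q}P$. Then
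$$
K_W+tA_W\sim_{\mathbb Q}p^*\bigl(f^*L+(t-1)(f^*L-K_{V^\sharp})\bigr)+(E-t\Xi).
$$
For $1\leq t\leq2$ the last summand is effective and $p$-exceptional. So $K_W+A_W$ is pseudo-effective and not big, $W(1)=S$, and $W(t)=V^\sharp$ for $1<t\leq2$. The natural maps are $f\circ p$ and $p$. Proposition 1.3 now gives the theorem. Q.E.D.\vspace{0.3cm}

{\bf 3.2. The anticanonical ring of a fibre.} In the notations of Theorem 1, set $\Lambda=-(K_{Y^\sharp}+V^\sharp)$. This is an integral Weil divisor, which is ${\mathbb Q}$-Cartier and $g$-ample, and
$$
V^\sharp\sim q\Lambda,\qquad-K_{Y^\sharp}\sim(q+1)\Lambda.
$$
A canonical surface pair is smooth at the points of its boundary [19, Theorem 4.5]. So $Y^\sharp$ is smooth at the generic point of every divisor of $V^\sharp$, and there $\Lambda$ restricts to $-K_{V^\sharp}$.

The sheaves ${\cal O}(j\Lambda)$ are Cohen--Macaulay [19, Corollary 5.25]. Hence the quotient ${\cal O}(j\Lambda)/{\cal O}(j\Lambda-V^\sharp)$ is a Cohen--Macaulay sheaf on $V^\sharp$. It agrees with ${\cal O}(-jK_{V^\sharp})$ in codimension one, and so everywhere. For $i\geq-q$ the divisor $i\Lambda-K_{Y^\sharp}$ is $g$-ample, so $R^1g_*{\cal O}(i\Lambda)=0$ by the Kawamata--Viehweg vanishing theorem. For all $j\geq0$ we obtain exact sequences
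\begin{equation}\label{c1}
0\to g_*{\cal O}((j-q)\Lambda)\to g_*{\cal O}(j\Lambda)\to f_*{\cal O}(-jK_{V^\sharp})\to0.
\end{equation}

Let $F\subset G$ be the fibres of $f$ and $g$ over a general point of $S$. The pair $(G,F)$ is canonical, and the same arguments apply to it. Set
$$
R_G=\bigoplus_{j\geq0}H^0(G,j\Lambda|_G),\qquad R_F=\bigoplus_{j\geq0}H^0(F,-jK_F).
$$
Then $G=\mathop{\rm Proj}R_G$, the divisor $F$ is given by an element $u\in R_G$ of degree $q$, and
\begin{equation}\label{c2}
R_G/(u)=R_F.
\end{equation}

{\bf Lemma 3.1.} {\it If $q\geq2$, then the homomorphism of graded algebras $R_G\to R_F$ has no section.}

{\bf Proof.} A section would give a homomorphism $R_F[u]\to R_G$. By (\ref{c2}) it is surjective, and the two sides have the same Hilbert function, so it is an isomorphism. Then $G$ is the projective cone over $F$ polarized by $-qK_F$.

Consider the ${\mathbb P}^1$-bundle ${\mathbb P}({\cal O}\oplus{\cal O}(-qK_F))$ over the smooth part of $F$. It maps birationally to $G$. One of its two distinguished sections is the pull back of $F$, and the other is contracted to the vertex. Let $a$ be the discrepancy of the second section with respect to $(G,F)$. Intersecting with a fibre of the bundle and using $K_G+F\sim_{\mathbb Q}-\frac1qF$, we get
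$$
-2+1=-\frac1q+a.
$$
So $a<0$, whereas $(G,F)$ is canonical. Q.E.D. for the lemma.\vspace{0.3cm}

{\bf 3.3. Proof of Theorem 2.} We start with (ii). Suppose that $R_F$ has homogeneous generators $x_1,\dots,x_l$ whose ideal of relations is generated in degrees less than $q$. Lift the $x_i$ to homogeneous elements of $R_G$. A generating relation, evaluated on the lifts, is an element of $(u)$ of degree less than $q$, and so is zero. This gives a section, contrary to Lemma 3.1.

For $F={\mathbb P}^1$ the ring $R_F$ has a single relation, of degree $2$. For a smooth del Pezzo surface of degree $1$, $2$, $3$ or at least $4$, the relations have degree $6$, $4$, $3$ or $2$ respectively. If $V$ is birational to a fibration into conics or del Pezzo surfaces, the relative minimal model program gives a Mori fibre space with $\dim F=1$ or $\dim F\leq2$ respectively. This proves (ii).

To prove (iii), let $n=\dim F\leq m$. Both $F$ and $G$ are Fano varieties with canonical singularities, and
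$$
(-K_G)^{n+1}=\frac{(q+1)^{n+1}}{q}(-K_F)^n\geq q^n(-K_F)^n.
$$
Canonical Fano varieties of a given dimension form a bounded family [22]. So $(-K_G)^{n+1}$ is bounded above, and $(-K_F)^n$ is bounded below by a positive number, in terms of $m$ only. This bounds $q$.

Let us prove (i). Suppose that $V$ is rationally connected and birational to $V^\sharp=S\times{\mathbb P}^1$, with $S$ smooth and projective. Then $S$ is rationally connected of dimension $M-1\geq1$, so $H^0(S,2K_S)=0$. Apply Theorem 1 to the projection onto $S$. By (ii) we have $q=2$. The sequences (\ref{c1}) for $j=1$ and $j=2$ read
$$
g_*{\cal O}(\Lambda)={\cal O}(-K_S)\otimes H^0({\mathbb P}^1,{\cal O}(2)),
$$
$$
0\to{\cal O}_S\to g_*{\cal O}(2\Lambda)\to{\cal O}(-2K_S)\otimes H^0({\mathbb P}^1,{\cal O}(4))\to0.
$$
The equation of the conic ${\mathbb P}^1\subset{\mathbb P}^2$ defines a subsheaf
$$
{\cal O}(-2K_S)\subset\mathop{\rm Sym}\nolimits^2g_*{\cal O}(\Lambda),
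$$
and multiplication of sections sends it to ${\cal O}_S\subset g_*{\cal O}(2\Lambda)$. This map is a section of $2K_S$, so it is zero. Hence on a general fibre the three generators of $R_F$ lift to $R_G$ together with their only relation. This contradicts Lemma 3.1.

A rational variety is both rationally connected and ruled, so $V$ is not rational. Q.E.D. for Theorem 2.\vspace{0.3cm}

{\bf 3.4. Proof of Theorem 6.} Suppose that the pair is not trivial. Apply Theorem 1 with $q=1$ to $V^\sharp=S\times{\mathbb P}^1\to S$, where $S$ is smooth and projective. This time let $F\subset G$ be the generic fibres, defined over the field $K={\mathbb C}(S)$.

By (\ref{c1}) the equality (\ref{c2}) holds over $K$, with $\deg u=1$. So the three-dimensional domain $R_G$ is generated by four elements of degree one, and they satisfy a quadratic relation. Thus $G\subset{\mathbb P}^3_K$ is a quadric surface and $F\cong{\mathbb P}^1_K$ is a smooth plane section. In particular, $G$ is geometrically irreducible and smooth along $F$.

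The projection from a $K$-point of $F$ maps $G$ birationally onto ${\mathbb P}^2_K$ and $F$ birationally onto a line. In suitable affine coordinates $(x,y)$ this line is $\{y=0\}$. So $Y$ is birational to $(S\times{\mathbb P}^1)\times{\mathbb P}^1$, with $V$ going to $(S\times{\mathbb P}^1)\times\{0\}$. Hence the pair is trivial, a contradiction.

A smooth cubic $V\subset{\mathbb P}^5$ satisfies $(A_1)$ with $D=0$. If $V$ is rational, then $({\mathbb P}^5,V)$ is birational to $({\mathbb A}^4\times{\mathbb A}^1,{\mathbb A}^4\times\{0\})$, that is, to ${\mathbb P}^5$ with a hyperplane. Q.E.D.

\section{Verification of the condition $(A_q)$}

{\bf 4.1. Proof of Theorem 3.} By the Lefschetz theorem, $\mathop{\rm Pic}Y\to\mathop{\rm Pic}V$ is an isomorphism. Write $2K_Y+3V\sim D+jV$, where $j\geq0$ and $D\geq0$ does not contain $V$. If $j=0$, then $(A_2)$ holds and Theorem 2 applies. If $j\geq1$, then $2K_V\sim D|_V+(j-1)V|_V$ is pseudo-effective, so $V$ is not even uniruled. Q.E.D.\vspace{0.3cm}

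{\bf 4.2. Proof of Theorem 4.} We first embed $V$ in a smooth variety $Y$. Let $H$ denote the hyperplane class or its pull back. For a hypersurface take $Y={\mathbb P}^{M+1}$, so that
$$
qK_Y+(q+1)V\sim(d-qr)H.
$$
A double space lies in the total space of the line bundle ${\cal O}_{{\mathbb P}^M}(d/2)$. Let $Y$ be the ${\mathbb P}^1$-bundle obtained by adding the divisor at infinity $E_\infty$. Then $V\sim2E_\infty+dH$ and $K_Y\sim-2E_\infty-(M+1+d/2)H$, so that
$$
qK_Y+(q+1)V\sim2E_\infty+(d-qr)H.
$$
In both cases the following two properties hold:

$(*)$ there is an effective divisor $D\sim qK_Y+(q+1)V$ not containing $V$;

$(**)$ the space $\mathop{\rm Cl}V\otimes{\mathbb Q}$ is spanned by restrictions of divisors on $Y$.

\noindent We resolve $V$ while keeping them. Let $\pi\colon Y'\to Y$ be the blow up of a smooth irreducible subvariety $B\subset\mathop{\rm Sing}V$ of codimension $c$ in $Y$, with exceptional divisor $E$. Let $\mu=\mathop{\rm mult}_BV$ and let $V'$ be the strict transform. Then
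$$
qK_{Y'}+(q+1)V'\sim\pi^*D+\bigl(q(c-1)-(q+1)\mu\bigr)E.
$$
So $(*)$ is preserved if
\begin{equation}\label{d1}
q(c-1)\geq(q+1)\mu,
\end{equation}
and $(**)$ is preserved if $V'$ is normal and $E\cap V'$ is irreducible.

An ordinary point is resolved by one blow up. Here $c=M+1$, the inequality (\ref{d1}) is our assumption, and $E\cap V'$ is a smooth hypersurface in ${\mathbb P}^M$. After these blow ups only quadratic singularities of rank at least $4$ remain. This class is stable under blow ups, as observed by Eckl and Pukhlikov [23]. We include the argument.

{\bf Lemma 4.1.} {\it If all singularities of $V$ are quadratic of rank at least $4$, then the same is true for $V'$. Moreover, $c\geq4$ and $E\cap V'$ is irreducible.}

{\bf Proof.} Near a point $o\in B$ choose coordinates with $B=\{z_1=\dots=z_c=0\}$. The equation of $V$ lies in $(z_1,\dots,z_c)^2$, so its quadratic part at $o$ is a form $Q(z_1,\dots,z_c)$. Hence $c\geq\mathop{\rm rk}Q\geq4$.

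The divisor $V'$ cuts out the quadric $\{Q=0\}$ on $\pi^{-1}(o)\cong{\mathbb P}^{c-1}$. So all fibres of $E\cap V'\to B$ are irreducible of the same dimension, and $E\cap V'$ is irreducible. At any point over $o$, a local equation of $V'$ restricts to a local equation of this quadric. The latter starts either with a non-zero linear form or with a quadratic form of rank $\mathop{\rm rk}Q$. So $V'$ is smooth or quadratic of rank at least $4$ at that point. Q.E.D. for the lemma.

In the situation of the lemma, $V'$ is a hypersurface which is smooth in codimension one, and so is normal. The inequality (\ref{d1}) holds because $\mu=2$, $c\geq4$ and $q\geq2$. By [24, Main Theorem I$^*$], the variety $V$ is resolved by a finite sequence of blow ups with smooth centres, each contained in the singular locus of the current strict transform. We arrive at a smooth pair satisfying $(A_q)$.

The inequality (\ref{d1}) also gives $c-1-\mu\geq0$ at every step, so $V$ has canonical singularities. Being a Fano variety, it is then rationally connected [25]. It remains to apply Theorem 2. Q.E.D.

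{\bf Remark 4.1.} For a hypersurface and $q=2$, one of the ordinary points may have any multiplicity $\mu\leq d-2$. Take for $D$ a cone of degree $d-2r$ with vertex at that point. The coefficient of $E$ in the new divisor is then
$$
(d-2r)+2M-3\mu=3(d-\mu)-4>0.
$$
The point is canonical since $\mu\leq M$, so the proof goes through and $V$ is not ruled. The bound is exact, because a hypersurface with a point of multiplicity $d-1$ is rational.\vspace{0.3cm}

{\bf 4.3. Proof of Theorem 5.} The relative anticanonical map embeds $V$ in a ${\mathbb P}^2$-bundle $\pi\colon Y={\mathbb P}({\cal E})\to S$. Let $\xi$ be the tautological class, with $\pi_*{\cal O}(\xi)={\cal E}$. For some divisor $L$ on $S$ we have
$$
V\sim2\xi+\pi^*L,\qquad K_Y\sim-3\xi+\pi^*(K_S+\det{\cal E}).
$$
The equation of $V$ is a symmetric map ${\cal E}^\vee\to{\cal E}(L)$, and its determinant gives $\Delta\sim2\det{\cal E}+3L$. Therefore
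$$
2K_Y+3V\sim\pi^*(2K_S+\Delta).
$$
The pull back of a member of $|2K_S+\Delta|$ does not contain $V$. Since the relative Picard number is one, $N^1(V)$ is spanned by $\xi|_V$ and the classes coming from $S$. So $(A_2)$ holds, and Theorem 2 applies. Q.E.D.

{\small
\section*{References}
\parindent=0pt \parskip=4pt

1. Pukhlikov A.V., Birational geometry of singular Fano varieties, Proc. Steklov Inst. Math. {\bf 264} (2009), 159--177.

2. Iskovskikh V.A. and Manin Yu.I., Three-dimensional quartics and counterexamples to the L\"uroth problem, Math. USSR Sb. {\bf 15} (1971), 141--166.

3. Pukhlikov A.V., Birational automorphisms of Fano hypersurfaces, Invent. Math. {\bf 134} (1998), 401--426.

4. de Fernex T., Birationally rigid hypersurfaces, Invent. Math. {\bf 192} (2013), 533--566; erratum, {\bf 203} (2016), 675--680.

5. Pukhlikov A.V., Birational geometry of Fano hypersurfaces of index two, Math. Ann. {\bf 366} (2016), 721--782.

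6. Pukhlikov A.V., Birational geometry of singular Fano hypersurfaces of index two, Manuscripta Math. {\bf 161} (2020), 161--203.

7. Koll\'ar J., Nonrational hypersurfaces, J. Amer. Math. Soc. {\bf 8} (1995), 241--249.

8. Schreieder S., Stably irrational hypersurfaces of small slopes, J. Amer. Math. Soc. {\bf 32} (2019), 1171--1199.

9. Hotchkiss J., The rationality problem for hypersurfaces of degree at least five, arXiv:2610.10509.

10. Katzarkov L., Kontsevich M., Pantev T. and Yu T.Y., Birational invariants from Hodge structures and quantum multiplication, preprint, 2025.

11. Cai J., Harder A. and Lee S., Irrational families of Fano weighted complete intersection fourfolds, arXiv:2610.18489.

12. Cavenaghi L.F., Katzarkov L., Pomerleano D. and Zhang Z., An atomic approach to Shokurov's conic-bundle conjecture, arXiv:2610.41174.

13. Sommese A.J., On manifolds that cannot be ample divisors, Math. Ann. {\bf 221} (1976), 55--72.

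14. Beltrametti M.C., de Fernex T. and Lanteri A., Ample subvarieties and rationally connected fibrations, arXiv:0704.0661.

15. de Fernex T. and Hacon C.D., Deformations of canonical pairs and Fano varieties, J. Reine Angew. Math. {\bf 651} (2011), 97--126.

16. Mella M. and Polastri E., Equivalent birational embeddings II: divisors, arXiv:0906.4859.

17. Russo F. and Staglian\`o G., Congruences of 5-secant conics and the rationality of some admissible cubic fourfolds, Duke Math. J. {\bf 168} (2019), 849--865.

18. Birkar C., Cascini P., Hacon C.D. and McKernan J., Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

19. Koll\'ar J. and Mori S., Birational Geometry of Algebraic Varieties, Cambridge Univ. Press, 1998.

20. Ein L., Lazarsfeld R., Musta\c t\u a M., Nakamaye M. and Popa M., Asymptotic invariants of base loci, Ann. Inst. Fourier {\bf 56} (2006), 1701--1734.

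21. Ein L., Lazarsfeld R., Musta\c t\u a M., Nakamaye M. and Popa M., Restricted volumes and base loci of linear series, Amer. J. Math. {\bf 131} (2009), 607--651.

22. Birkar C., Singularities of linear systems and boundedness of Fano varieties, Ann. of Math. {\bf 193} (2021), 347--405.

23. Eckl Th. and Pukhlikov A.V., On the locus of nonrigid hypersurfaces, in: Automorphisms in Birational and Affine Geometry, Springer, 2014, 121--139.

24. Hironaka H., Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, Ann. of Math. {\bf 79} (1964), 109--326.

25. Zhang Q., Rational connectedness of log ${\mathbb Q}$-Fano varieties, J. Reine Angew. Math. {\bf 590} (2006), 131--142.
}

\end{document}
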